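# Supremum-norm rates and a Bernstein–von Mises theorem for Dirichlet process mixtures of normals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pointwise oracle inequality for Dirichlet process location mixtures of normals on ℝ^d. With a suitable bandwidth, the posterior contracts in supremum norm at the minimax rate n^{−β/(2β+d)}, for every Hölder smoothness β>0. With the usual hierarchical prior on the bandwidth, the exact worst-case rate is n^{−β/(2β+2d)}, and the minimax rate holds for self-similar densities. All rates are up to logarithms. In dimension one we prove a Donsker theorem for the posterior distribution function and Bernstein–von Mises theorems for linear functionals.

## 1. Introduction

Let X₁,…,Xₙ be i.i.d. with law P₀ and density f₀ on ℝ^d. Let φ_σ be the N(0,σ²I) density, and φ=φ₁. The Dirichlet process mixture prior is the law of
$$f_{P,\sigma}=\varphi_\sigma*P,\qquad P\sim \mathrm{DP}(\alpha).$$
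Its posterior contracts at near-minimax rates in Hellinger distance [GV07, KRV10, STG13]. We ask how well it recovers f₀ uniformly, and whether its credible sets for functionals are confidence sets.

**Previous supremum-norm results.** Giné and Nickl [GN11] obtained a near-parametric rate when f₀ is itself a normal mixture. For β-smooth densities and d=1, their testing method gives n^{−(β−1/2)/(2β+1)} up to logarithms; Scricciolo [S14] carried this out for mixture priors. That bound loses a power of n and is void for β≤1/2. Optimal rates are known for wavelet and histogram priors [C14, N22].

The minimax rate for the hierarchical mixture prior with d=1 is asserted in [S16, Proposition 3]. The proof (Appendix A of the arXiv version) bounds the pointwise deviation of a kernel estimator by its L¹ norm, which is not valid. Theorem 2(c) below gives a fixed Hölder density at which the minimax rate fails.

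**Previous Bernstein–von Mises (BvM) results.** These cover series, histogram and Gaussian process priors [RR12, CN14, CR15, R26], the unsmoothed Dirichlet process [RV20], and a Euclidean parameter of a mixture kernel [FNV24]. Valid inference can also be obtained by correcting the posterior [YFHR23]. I know of no BvM theorem for functionals of the density under the uncorrected Dirichlet mixture posterior.

**Method.** Ning and Castillo [NC22], building on [C14, CN14, CR15], bound posterior exponential moments by moving the parameter along a local path and changing variables in the prior. Doing so uniformly over localized directions gives supremum-norm rates and Donsker theorems for the Cox model.

Their paths shift wavelet coefficients, which a mixture does not have. We use instead the map
$$G\longmapsto(1-\chi)G+A$$
on the unnormalized mixing measure. Here χ is a bump slightly wider than the kernel, and A has polylogarithmically many atoms. The change of variables costs only exp(polylog n). The main work (Proposition 4) is to show that this map raises the likelihood whenever the density is wrong at the centre of the bump, regardless of the fit elsewhere.

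## 2. Results

Throughout, α is a finite measure with Lebesgue density at least c·exp(−|x|^κ), and
$$f_0(x)\le De^{-|x|^\tau},$$
for some c,κ,D>0 and τ∈(0,1]. We write |ν| for total variation.

The notation a≼b means a≤(log n)^K b for large n. The exponent K depends only on the constants in the assumptions and may change from line to line. We write a≈b if a≼b≼a.

The class 𝓕_β consists of the densities as above that have β-Hölder norm at most D and satisfy
$$|\partial^kf_0|\le Df_0^{1-|k|/\beta},\qquad 1\le |k|<\beta .$$
This is the flatness condition of [RS17]. For β≤2 it is automatic after enlarging D. Zeros and compact support are allowed.

The *hierarchical prior* draws σ independently of P from a density π with
$$\exp\{-C\sigma^{-d}\log^C(6/\sigma)\}\le\pi(\sigma)\le C\exp(-c\sigma^{-d}),\qquad 0<\sigma\le2. \tag{1}$$
An example is a gamma prior on σ^{−d}.

Fix γ∈(0,1/d) and let Σₙ=[n^{−1/d},n^{−γ}]. We use two modes of convergence.

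- A statement holds *a posteriori* if its posterior probability tends to 1 in P₀-probability.
- It holds *uniformly on Σₙ* if the infimum over σ∈Σₙ of its posterior probability given σ tends to 1 in P₀-probability. This covers deterministic, data-driven and random bandwidths in Σₙ.

Put ℒ(f)=∑ᵢ log f(Xᵢ) and ℒ\*_σ=sup_P ℒ(f_{P,σ}).

**Theorem 1 (pointwise oracle inequality).** There is K such that the following holds with
$$b_\sigma(x)=\inf_{Q\ge0,\ |Q|\le n}\ \sup_{|y-x|\le\sigma(\log n)^K}\big|\sqrt{f_{Q,\sigma}(y)}-\sqrt{f_0(y)}\big| .$$

(a) Uniformly on Σₙ, for all x∈ℝ^d simultaneously,
$$\big|\sqrt{f_{P,\sigma}(x)}-\sqrt{f_0(x)}\big|\preceq b_\sigma(x)+(n\sigma^d)^{-1/2}.$$

(b) With P₀-probability tending to 1, for all σ∈Σₙ, all probability measures P and all x,
$$\big|\sqrt{f_{P,\sigma}(x)}-\sqrt{f_0(x)}\big|\preceq b_\sigma(x)+\Big(\frac{1+\mathcal L^*_\sigma-\mathcal L(f_{P,\sigma})}{n\sigma^d}\Big)^{1/2}.$$

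Let H_s=inf_P ‖√f_{P,s}−√f₀‖₂. Call f₀∈𝓕_β *self-similar* if, for small s and large T,
$$H_s\le Cs^\beta,\qquad \int_{|\xi|\ge T}|\hat f_0|^2\ge T^{-2\beta}(\log T)^{-C}.$$
The first condition is the approximation property behind the known Hellinger rates; [STG13, Theorem 3] gives sufficient conditions for it. The second says that f₀ is not smoother than β. An example is f₀(x)∝φ(x)(2+∑_{i≥1} i^{−2}2^{−iβ}cos(2^i x₁)).

**Theorem 2 (supremum norm).** Let β>0 and f₀∈𝓕_β.

(a) Uniformly on Σₙ,
$$\|f_{P,\sigma}-f_0\|_\infty\preceq\sigma^\beta+(n\sigma^d)^{-1/2}.$$
For σ≈n^{−1/(2β+d)} this is the minimax rate n^{−β/(2β+d)}, up to logarithms.

(b) Under the hierarchical prior, ‖f_{P,σ}−f₀‖_∞≼n^{−β/(2β+2d)} a posteriori.

(c) The exponent in (b) is exact. If D is large enough, there is a fixed f₀∈𝓕_β such that, along a subsequence, ‖f_{P,σ}−f₀‖_∞≽n^{−β/(2β+2d)} a posteriori.

(d) Under the hierarchical prior, if f₀ is self-similar, then a posteriori σ≈n^{−1/(2β+d)} and ‖f_{P,σ}−f₀‖_∞≼n^{−β/(2β+d)}.

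For d=1, even the rate in (b) is polynomially faster than n^{−(β−1/2)/(2β+1)}, for every β.

Now let d=1. Write F, F₀ and 𝔽ₙ for the distribution functions of f_{P,σ}, f₀ and the sample. The Bayesian bootstrap is F^B(t)=∑Eᵢ1{Xᵢ≤t}/∑Eᵢ, where the Eᵢ are i.i.d. standard exponentials independent of the data.

**Theorem 3 (BvM).** Let d=1, β>0 and f₀∈𝓕_β.

(a) The posterior can be coupled with the Bayesian bootstrap so that, uniformly on Σₙ,
$$\|F-F^B\|_\infty\preceq\sigma^{\beta+1}+\sqrt{\sigma/n}.$$

(b) Suppose that σ∈[1/n,n^{−γ}] a posteriori, for some γ>1/(2β+2). Then the posterior law of √n(F−𝔽ₙ) converges weakly in ℓ^∞(ℝ), in P₀-probability, to the F₀-Brownian bridge. For every ψ of bounded variation, in the same sense,
$$\sqrt n\Big(\int\psi f_{P,\sigma}-\frac1n\sum_i\psi(X_i)\Big)\rightsquigarrow N\big(0,\operatorname{Var}_{P_0}\psi\big). \tag{2}$$
If σ≈n^{−1/(2β+1)} a posteriori, then (2) also holds for every bounded Hölder function ψ of exponent greater than 1/2.

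(c) The threshold is sharp. If γ<1/(2β+2) and D is large enough, there is f₀∈𝓕_β such that, along a subsequence,
$$\inf_{P,\ \sigma\ge n^{-\gamma}}\sqrt n\|F-F_0\|_\infty\to\infty .$$

By Theorem 2(d), all of (b) applies to the hierarchical prior at every self-similar f₀, without knowledge of β. Under (b), the fixed-width credible band centred at 𝔽ₙ has asymptotically the Kolmogorov–Smirnov radius, and hence its nominal frequentist coverage.

The logarithmic factors are not optimized. The BvM results are one-dimensional, and for the hierarchical prior they are proved only under self-similarity.

## 3. A deterministic local improvement of the likelihood

In this section the bandwidth is 1, and c,C>0 depend only on d. Let L be sufficiently large, and put
$$\eta=e^{-L},\qquad m=\lceil L\rceil,\qquad \lambda_\nu=\varphi*\nu .$$
Partition ℝ^d into half-open cubes of side 1/L, called *cells*. A *box* is a product of intervals. The letter j always denotes a multi-index in {0,1}^d.

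Fourier inversion and orthogonality of the Hermite polynomials give
$$\|\partial^k\varphi\|_\infty\le2^{|k|}\sqrt{k!},\qquad\|\partial^k\varphi\|_1\le\sqrt{k!}. \tag{3}$$

The first lemma is a local relative of the derivative bounds used in empirical Bayes theory [JZ09, CW26].

**Lemma 1.** Let ν be a signed measure with |ν|≤e^{2L}, and let u=λ_ν. Let I be a cell and S≥sup_I|u|+η^{10}.

(i) On I we have |∂^k u|≤√(k!) L^{4|k|}S for every k.

(ii) If ν≥0, then u+η^{10} varies by a factor of at most 2 on I.

*Proof.* Let w be smooth on an interval of length 1/L. Markov's polynomial inequality, applied to its Taylor polynomial of degree m−1, gives
$$\|w'\|_\infty\le 2m^2L\big(\|w\|_\infty+2L^{-m}\|w^{(m)}\|_\infty/m!\big).$$
Apply this to ∂^k u in coordinate l. By (3),
$$\|\partial_l^m\partial^ku\|_\infty\le e^{2L}3^{|k|+m}\sqrt{k!}\,m!.$$
So a_k=sup_I|∂^k u|/√(k!) satisfies a_{k+e_l}≤3L³(a_k+3^{|k|}η^{10}). Part (i) follows by induction.

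For (ii), split ∫|x−θ|φ(x−θ)ν(dθ) at |x−θ|=6√L. This gives |∇u|≤6√L(u+η^{10}), and I has diameter √d/L. ∎

Set r=L^{4d+6} and
$$\chi(x)=\tfrac12e^{-|x|^2/(2r^2)},\qquad \omega(x)=\varphi*\chi(x)=\tfrac12\Big(\frac{r^2}{1+r^2}\Big)^{d/2}e^{-|x|^2/(2+2r^2)}.$$
Multiplication by χ nearly commutes with convolution by φ. The error is controlled by the local size of λ_ν, which may be far smaller than |ν|.

**Lemma 2.** In the setting of Lemma 1, suppose I⊂{|x|≤5r√L}. Then on I,
$$|\lambda_{\chi\nu}-\omega u|\le CL^{-4d-1}\omega S,\qquad|\partial^j\lambda_{\chi\nu}|\le CL^{4d}\omega S.$$

*Proof.* The one-dimensional Hermite polynomials satisfy
$$|He_k(y)|=|E(y+iZ)^k|\le(|y|+\sqrt k)^k\le\sqrt{k!}\,(2+2|y|)^k,$$
where Z is standard normal. Hence |∂^kω|≤√(k!) δ^{|k|}ω on I, with δ=L^{−4d−5}.

The Hermite expansion of y↦χ(x+y) has coefficients ∂^kω(x)/k!. Multiply it by φ(y), put y=θ−x, and integrate against ν(dθ). The series converges uniformly in θ by (3), and we obtain
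$$\lambda_{\chi\nu}(x)=\sum_k\frac{\partial^k\omega(x)\,\partial^ku(x)}{k!}.$$
The term k=0 is ωu. By Lemma 1, term k is at most (δL⁴)^{|k|}ωS in absolute value. Its ∂^j derivative is at most CL^{4d}(2δL⁴)^{|k|}ωS. Summing proves both bounds. ∎

The next lemma is moment matching, as in [GV07].

**Lemma 3.** Let H≥0 have mass at most e^{2L} and be carried by J₀ closed unit cubes, with J=J₀m^d≤e^{2L}. There are wᵢ⁰≥0 and points zᵢ⁰ in these cubes, i≤J, such that every member of
$$\mathcal A(H)=\Big\{A=\sum_{i\le J}w_i\delta_{z_i}:\ (w_i,z_i)\in(w_i^0,z_i^0)+[0,\eta^{13}]^{d+1}\Big\}$$
satisfies ‖∂^jλ_{A−H}‖_p≤η^{10} for all j and p∈{1,∞}.

*Proof.* On each cube, Carathéodory's theorem gives a positive measure with at most m^d atoms and the same moments of degree less than m as the corresponding part of H. Expand θ↦∂^jφ(x−θ) about the centre of the cube. By (3), the total error in L^p is at most
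$$2e^{2L}\sum_{|k|=m}\frac{\|\partial^{k+j}\varphi\|_p}{k!}\le \frac{e^{2L}C^m}{\sqrt{m!}}\le\eta^{11}.$$
Perturbing the weights and locations adds at most C(e^{2L}+J)η^{13}≤Cη^{11}. ∎

Let Y₁,…,Yₙ be arbitrary points with n≤e^L, and let N=∑δ_{Yᵢ}. For finite positive measures G define
$$\ell(G)=\sum_i\log\lambda_G(Y_i)-|G|,\qquad\mathcal G=\{G:\ |G|\le e^L,\ \min_i\lambda_G(Y_i)\ge\eta^3\}.$$

**Proposition 4.** Let I₀ be a cell, and take its centre as the origin. Let W={|x|≤L^{4d+7}}. Let Q≥0 with |Q|≤e^L, put q=λ_Q, and let B≥1. Suppose that
$$\Big|\sqrt{N(U)}-\big(\textstyle\int_Uq\big)^{1/2}\Big|\le B \tag{4}$$
for all boxes U⊂W with sides at most 1. Put M(G)=sup_{I₀}|√λ_G−√q|.

Then there is H≥0 with |H|≤e^L, carried by at most L^C unit cubes in W, such that for all G∈𝒢 and A∈𝒜(H),
$$\ell\big((1-\chi)G+A\big)-\ell(G)\ge L^{-C}M(G)^2-L^CB^2 .$$

*Proof.* Call a cell *near* if it meets {|x|≤4r√L}, and *far* otherwise. On a near cell, η⁹≤ω≤1/2 and ω varies by a factor of at most 2.

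Add to Q twice Lebesgue measure on W. This changes B and M(G) by at most √2. We may therefore assume that |Q|≤2e^L and that q≥1 on near cells.

Let H be the restriction of χQ to the lattice unit cubes meeting {|x|≤6r√L}. The omitted mass is at most η^{17}. Hence, for A∈𝒜(H),
$$\|\partial^j\lambda_{A-\chi Q}\|_p\le2\eta^{10},\qquad p\in\{1,\infty\}. \tag{5}$$
Write λ=λ_G, λ′=λ_{(1−χ)G+A}, Δ=λ′−λ and u=q−λ. We must bound from below
$$\int\log(\lambda'/\lambda)\,dN-\int\Delta\,dx. \tag{6}$$

*Step 1: far cells.* We have sup_θ φ(x−θ)χ(θ)≤exp(−|x|²/(2+2r²)), which is at most η⁷ on far cells. So λ′≥λ−η⁶≥(1−η³)λ at each far data point. The same Gaussian bound and (5) give ∫_far Δ≤∫_far λ_A≤1. The far cells together contribute at least −2 to (6).

*Step 2: estimates on a near cell I.* A subscript I on ω, q, λ or λ′ denotes the value at the centre of I. Let S=1+sup_I|u|.

Since Δ=λ_{χ(Q−G)}+λ_{A−χQ}, Lemma 2 and (5) give
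$$|\Delta-\omega u|\le CL^{-4d-1}\omega S,\qquad|\partial^j\Delta|\le CL^{4d}\omega S. \tag{7}$$
By Lemma 1(ii), q varies on I by a factor of at most 3, and λ+1 by a factor of at most 2. Thus S≤5(λ+q) throughout I. The first bound in (7) then yields
$$\tfrac14(\lambda+\omega q)\le\lambda'\le\lambda+q. \tag{8}$$

In particular λ′≥η^{10}. By Lemma 1, λ′ varies on I by a factor of at most 4, and |∂^jλ′|≤8L^{4|j|}λ′. Consequently v=Δ/λ′ satisfies
$$|\partial^jv|\le CL^{8d}\omega_IS/\lambda'_I. \tag{9}$$

Since log(λ′/λ)≥v, the contribution of I to (6) is at least
$$T_I:=\int_Iv\,dN-\int_I\Delta\,dx=\int_I\frac{\Delta(u-\Delta)}{\lambda'}\,dx+\int_Iv\,(dN-q\,dx).$$
For the first integral on the right, (7) gives
$$\Delta(u-\Delta)\ge\omega(1-\omega)u^2-CL^{-4d-1}\omega S^2.$$

For the second, apply the fundamental theorem of calculus in each coordinate. For any signed measure μ this gives the Koksma–Hlawka bound
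$$\Big|\int_Iv\,d\mu\Big|\le2^d\max_j\sup_I|\partial^jv|\ \sup_{U\subset I\text{ box}}|\mu(U)|.$$
For μ=N−q dx, condition (4) bounds the last supremum by CD_I, where D_I=B√q_I+B². Using (9), we obtain
$$T_I\ge\frac{\omega_I}{\lambda'_I}\Big(c\int_Iu^2-CL^{-4d-1}S^2-CL^{8d}SD_I\Big). \tag{10}$$

*Step 3: three cases.* Put Λ=L^{12d+1} and M_I=sup_I|√λ−√q|. Note that M_I²≤CS²/(λ_I+q_I). We claim that
$$T_I\ge cL^{-4d}\omega_IM_I^2-C\Lambda^2B^2. \tag{11}$$

*Case 1: S≥ΛD_I.* Then sup_I|u|≥S/2. By Lemma 1, the first derivatives of u are at most L⁴S. So |u|≥S/4 on a subset of I of volume at least cL^{−4d}. The first term in (10) therefore dominates, and T_I≥cL^{−4d}ω_I S²/λ′_I. Now (8) gives (11).

*Case 2: S<ΛD_I and √q_I≥12ΛB.* Then D_I≤2B√q_I and S≤q_I/6. Hence λ≥q_I/6 on I, and λ′_I≥cq_I. By (10), T_I≥−CΛ²B². Also M_I²≤CS²/q_I≤CΛ²B². This gives (11).

*Case 3: S<ΛD_I and √q_I<12ΛB.* Then S, N(I) and M_I² are all at most CΛ²B². By (8), v=1−λ/λ′≥−3. By (7), Δ≤CS. So T_I≥−CΛ²B² directly from its definition, and (11) follows.

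Finally, sum (11) over the at most L^C near cells. Keep the positive term only for I₀, where ω_{I₀}≥1/4. ∎

## 4. Change of variables and proof of Theorem 1

From now on
$$L=(\log n)^{2+\kappa/\tau},\qquad R=(4\log n)^{1/\tau}.$$
Thus η is smaller than every power of 1/n.

Let Ωₙ be the event that the Xᵢ are distinct, that max|Xᵢ|≤R, and that for every box U,
$$\big|\sqrt{\#\{i:X_i\in U\}}-\sqrt{nP_0(U)}\big|\le\log n. \tag{12}$$
The Vapnik–Chervonenkis relative deviation inequalities [BBL05, Theorem 5.1] bound the left side of (12) by C√(log n), for all boxes at once, with probability at least 1−1/n. Together with the tail assumption, this gives P₀(Ωₙ)→1. We work on Ωₙ.

### 4.1. The gamma process

Fix σ∈[n^{−1/d},1] and rescale space by 1/σ. Set Yᵢ=Xᵢ/σ, and keep the names α and P for the rescaled measures. The density of α is now at least η on {|y|≤3R/σ}.

Let E denote expectation for the gamma process G with Laplace functional
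$$Ee^{-G(g)}=\exp\Big(-\int\log(1+g)\,d\alpha\Big).$$
Then G/|G|∼DP(α), independently of |G|∼Gamma(|α|,1). For nonnegative Ψ,
$$E\big[\Psi((1-\chi)G)e^{G(\chi)}\big]=e^{-\int\log(1-\chi)d\alpha}E\Psi(G)\le2^{|\alpha|}E\Psi(G), \tag{13}$$
$$E\int\Psi(G,z)\,G(dz)=\iint E\Psi(G+w\delta_z,z)\,e^{-w}dw\,\alpha(dz). \tag{14}$$
Identity (13) is the quasi-invariance studied in [TVY01]; it follows by comparing Laplace functionals. Identity (14) is Mecke's formula.

Put p(G)=∏ᵢλ_G(Yᵢ) and Z=Ep(G). Let **P**, with expectation **E**, be the law with density p/Z relative to the gamma process. Under **P**, the measure G/|G| has the posterior law given σ. Moreover |G|∼Gamma(n+|α|,1), and
$$\lambda_G(y)=|G|\,\sigma^df_{P,\sigma}(\sigma y). \tag{15}$$

By (14) and monotonicity of λ_G in G,
$$Z\ge\lambda_\alpha(Y_i)\,E\prod_{l\ne i}\lambda_G(Y_l).$$
Hence **E**[1/λ_G(Yᵢ)]≤1/λ_α(Yᵢ)≤C/η. Markov's inequality and gamma concentration show that, with **P**-probability at least 1−Cη,
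$$G\in\mathcal G,\qquad\big||G|-n\big|\le L\sqrt n. \tag{16}$$

Introduce latent variables θᵢ that are independent given G, with laws φ(Yᵢ−θ)G(dθ)/λ_G(Yᵢ). By the conjugacy of the gamma process, that is, by iterating (14), we can write on an extended space
$$G=G_0+\sum_iE_i\delta_{\theta_i}. \tag{17}$$
Here G₀ has the prior law, the Eᵢ are i.i.d. standard exponentials, and G₀, (Eᵢ), (θᵢ) are independent.

For G∈𝒢 we have **P**(|θᵢ−Yᵢ|>L | G)≤exp(4L−L²/2). So, with probability 1−o(1) uniformly in σ,
$$|G_0|\le L,\qquad\max_iE_i\le L,\qquad\max_i|\theta_i-Y_i|\le L. \tag{18}$$
If σ∈Σₙ, then R/σ≥2L. In that case (15)–(18) imply
$$\sup_{|x|>2R}f_{P,\sigma}(x)\preceq\frac1{n\sigma^d},\qquad\int_{|x|>2R}f_{P,\sigma}\preceq\frac1n. \tag{19}$$

### 4.2. The change of variables

For A=∑_{i≤J}wᵢδ_{zᵢ}, let μ(dA)=∏dwᵢ α(dzᵢ). Suppose Ψ≥0 vanishes when |G|>e^{2L}. Then (14) gives
$$\iint E\Psi(G+w\delta_z)e^{-w}dw\,\alpha(dz)=E[|G|\Psi(G)]\le e^{2L}E\Psi(G).$$
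Applying this J times yields
$$\int E\big[p(G+A)1\{|G+A|\le e^{2L}\}\big]e^{-|A|}\mu(dA)\le e^{2LJ}Z. \tag{20}$$

Combining (20) with (13), we get for |H|≤e^L that
$$\int_{\mathcal A(H)}\mathbf E\big[e^{\ell((1-\chi)G+A)-\ell(G)}1_{\mathcal G}\big]\mu(dA)\le2^{|\alpha|}e^{2LJ}. \tag{21}$$
If the atoms of all members of 𝒜(H) lie in {|y|≤3R/σ}, then also
$$\mu(\mathcal A(H))\ge e^{-CLJ}. \tag{22}$$

### 4.3. Proof of Theorem 1

Let σ∈Σₙ. Choose K with (log n)^K≥2L^{4d+7}.

Fix a cell I₀ and its window W. Choose a measure of mass at most n whose square-root approximation error on σW is within 1/n of the infimum. Call this error b. Then b≤b_σ(x)+1/n for every x∈σI₀.

Let Q be n times the rescaled measure. On W,
$$\big|\sqrt{\lambda_Q(y)}-\sqrt{n\sigma^df_0(\sigma y)}\big|\le\sqrt{n\sigma^d}\,b. \tag{23}$$
By (12) and the triangle inequality in L²(U), condition (4) holds with B=log n+√(nσ^d) b.

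(a) Suppose I₀ meets {|y|≤2R/σ}. Proposition 4, (21) and (22), with J≤L^C, give the exponential moment bound
$$\mathbf E\big[\exp(L^{-C}M(G)^2)1_{\mathcal G}\big]\le\exp(L^{C'}B^2).$$
Thus M(G)≼B on 𝒢, except with probability η. There are at most n² such cells, so a union bound covers them all.

Now use (23) and (15). By (16), replacing |G| by n changes √f_{P,σ} by a factor 1+O(L/√n), which is harmless since f₀≤D. This proves (a) for |x|≤2R. For |x|>2R, use (19) and f₀≤Dn^{−4}.

(b) Given P, take G=nP+ηN. Then G∈𝒢, ℓ(G)≥ℓ(nP)−1 and 0≤λ_G−λ_{nP}≤1. Along any ray, ℓ is maximized at total mass n. Hence
$$\sup\ell-\ell(nP)=\mathcal L_\sigma^*-\mathcal L(f_{P,\sigma}).$$
Proposition 4 therefore gives M(G)²≼B²+ℒ\*_σ−ℒ(f_{P,σ}) on every cell. Conclude with (23). ∎

## 5. Proof of Theorem 2

### Part (a)

Taylor's formula, flatness and Young's inequality give, for every ε>0,
$$|f_0(x+y)-f_0(x)|\le\varepsilon f_0(x)+C_\varepsilon|y|^\beta. \tag{24}$$

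Choose ζ∈C_c^∞ with ∫ζ=1 such that φ∗ζ has vanishing moments of orders 1≤|k|<β. This is possible because the conditions form a triangular system in the moments of ζ. Put ζ_σ=σ^{−d}ζ(·/σ). Then ‖φ_σ∗ζ_σ∗f₀−f₀‖_∞≤Cσ^β.

By (24) with ε=1/‖ζ‖₁, we have ζ_σ∗f₀≥−Cσ^β. So the measure Q_σ with density (ζ_σ∗f₀)₊ has bounded mass and satisfies
$$\|f_{Q_\sigma,\sigma}-f_0\|_\infty\le C\sigma^\beta. \tag{25}$$
It follows that |√f_{Q_σ,σ}−√f₀|≤Cσ^β/√(f₀+σ^β).

By (24), f₀(x)+σ^β≼f₀(y)+σ^β whenever |y−x|≼σ. Hence
$$b_\sigma(x)\preceq\frac{\sigma^\beta}{\sqrt{f_0(x)+\sigma^\beta}}. \tag{26}$$
Finally, |√f−√f₀|≤a implies |f−f₀|≤2a√f₀+a². Part (a) now follows from Theorem 1(a).

### The marginal likelihood

Let mₙ=∫e^{ℒ(f)}dΠ(f), where Π is the hierarchical prior.

**Lemma 5.** Let s=sₙ∈[n^{−1/d},1] be deterministic. For a suitable K, with P₀-probability tending to 1,
$$\log m_n\ge\mathcal L_s^*-(\log n)^Ks^{-d}, \tag{27}$$
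$$\log m_n\ge\mathcal L(f_0)-\Xi_s,\qquad\text{where }\ \Xi_s=(\log n)^K(s^{-d}+nH_s^2). \tag{28}$$

*Proof.* Rescale by 1/s. Choose P with ℒ(f_{P,s})≥ℒ\*_s−1. Projecting P onto the ball of radius R/s does not decrease the likelihood, so assume that P is carried by this ball.

Apply Lemma 3 to H=nP+ηN, with J≼s^{−d}. Since λ_H(Yᵢ)≥cη, every A∈𝒜(H) has ℓ(A)≥sup ℓ−4. Because p(G+A)≥p(A), inequalities (20) and (22) give
$$\log Z\ge\sup\ell-CLJ.$$

Let mₙ(s) be the marginal likelihood at bandwidth s. We have
$$Z=s^{dn}m_n(s)E|G|^n,\qquad \sup\ell=\mathcal L_s^*+n\log(ns^d)-n,$$
and log E|G|ⁿ=n log n−n+O(log n). Therefore log mₙ(s)≥ℒ\*_s−CLJ.

For σ∈[s,s+s/n] we have φ_σ≥(s/σ)^dφ_s, so mₙ(σ)≥e^{−d}mₙ(s). Integrating over this interval with (1) proves (27).

For (28), take a mixing distribution whose squared Hellinger error is at most H_s²+1/n. Mix it, with weight 1/n, with the density proportional to exp(−|x|^τ). The resulting bandwidth-s mixture g satisfies f₀/g≤Cn and ‖√g−√f₀‖₂²≤H_s²+3/n.

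By [GV07, Lemma 8],
$$\mathrm{KL}(f_0,g)\le C\|\sqrt g-\sqrt{f_0}\|_2^2\,\big(1+\log\|f_0/g\|_\infty\big).$$
The variable T=ℒ(f₀)−ℒ(g) has E₀e^{−T}≤1, where E₀ is expectation under the true law. So E₀T₊≤1+n·KL(f₀,g). By Markov's inequality, T≼1+nH_s² with probability tending to 1. Since ℒ\*_s≥ℒ(g), (28) follows from (27). ∎

For any parameter set 𝓑 and any test ϕₙ, Fubini's theorem gives
$$E_0\Big[(1-\phi_n)\int_{\mathcal B}e^{\mathcal L(f)-\mathcal L(f_0)}d\Pi\Big]\le\int_{\mathcal B}E_f(1-\phi_n)\,d\Pi. \tag{29}$$
By (28), the posterior mass of 𝓑 tends to 0 if E₀ϕₙ→0 and the right side of (29) is o(e^{−Ξ_s}). Taking ϕₙ=0 and using (1), we obtain
$$\sigma^{-d}\preceq s^{-d}+nH_s^2\quad\text{a posteriori}. \tag{30}$$

### Part (b)

Take s=n^{−1/(β+d)}. Both f₀ and f_{Q_s,s}≤φ_s∗|ζ_s|∗f₀ have mass O(1/n) outside {|x|≤2R}. So (25) gives
$$\|\sqrt{f_{Q_s,s}}-\sqrt{f_0}\|_2^2\le\|f_{Q_s,s}-f_0\|_1\preceq s^\beta.$$
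Normalizing Q_s at most doubles the Hellinger distance, so H_s²≼s^β. By (30), σ^{−d}≼n^{d/(β+d)} a posteriori.

Put t=n^{−1/(2β+2d)}. The last bound says that (nσ^d)^{−1/2}≼t^β. On {σ≤t}, part (a) therefore gives the rate t^β.

On {σ>t}, the density f=f_{P,σ} is also a normal mixture with bandwidth t. The set {ℒ(f)<log mₙ−log n} has posterior mass at most 1/n. Outside it, (27) gives ℒ\*_t−ℒ(f)≼t^{−d}. Theorem 1(b) at bandwidth t and (26) now yield
$$\|f-f_0\|_\infty\preceq t^\beta+(nt^{2d})^{-1/2}=2t^\beta .$$

### Part (c)

A single resolution parameter chosen by the likelihood overlooks narrow spikes. This mechanism is known for other priors [HRS15, CR21].

For h₀=1 and 0<hᵢ≤hᵢ₋₁/2, define
$$f_0(x)=p_0\varphi(x)+\sum_{i\ge1}2^{-i}h_i^\beta\varphi(x/h_i), \tag{31}$$
where p₀≥1/2 makes the integral 1. The functions h^βφ(·/h), h≤1, satisfy the Hölder, flatness and tail bounds uniformly in h. By the triangle inequality, and Jensen's inequality for flatness, f₀∈𝓕_β for a D that does not depend on (hᵢ).

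Let ψ be a nonzero even Schwartz function whose Fourier transform is nonnegative and supported in {1≤|ξ|≤2}. Put ψ_h=h^{−d}ψ(·/h) and take h=hᵢ. Every term of (31) has nonnegative integral against ψ_h, and term i contributes c2^{−i}h^β. On the other hand, if σ≥Lh, then |∫ψ_h f_{P,σ}|≤Ch^{−d}exp(−L²/2).

Thus, if 2^i≤log n and h=hᵢ≥1/n,
$$\int\psi_h(f_0-f_{P,\sigma})\succeq h^\beta\qquad\text{for all }P\text{ and all }\sigma\ge Lh. \tag{32}$$

Choose nᵢ inductively, so large that log nᵢ≥max(2^i,1/hᵢ₋₁) and
$$h_i:=n_i^{-1/(2\beta+2d)}(\log n_i)^{-K_0}\le h_{i-1}/2.$$
Here K₀ is a constant fixed below. Take n=nᵢ and s=hᵢ₋₁.

Let g be the sum of the terms of (31) preceding term i. It is an unnormalized mixture with bandwidth s, and g≥φ/2. Therefore
$$H_s\le2\|\sqrt{f_0}-\sqrt g\|_2\le2\|(f_0-g)/\sqrt g\|_2\le Ch_i^{\beta+d/2}.$$
By (30), a posteriori,
$$\sigma^{-d}\preceq1+nh_i^{2\beta+d}=1+h_i^{-d}(\log n)^{-K_0(2\beta+2d)}.$$
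The exponent hidden in ≼ does not depend on K₀. So for K₀ large, σ≥Lhᵢ a posteriori. Since ‖ψ_h‖₁=‖ψ‖₁, inequality (32) proves (c).

### Part (d)

Take s=n^{−1/(2β+d)}. Then Ξ_s≼s^{−d}=ns^{2β}, and (30) gives σ≽s a posteriori.

For the upper bound on σ, let h=s(log n)^{K₁}. Let ρ be an even Schwartz function whose Fourier transform takes values in [0,1], equals 1 on {|ξ|≤1/2}, and vanishes on {|ξ|≥1}. Put ψ=f₀−ρ_h∗f₀, where ρ_h=h^{−d}ρ(·/h).

Then ‖ψ‖_∞≤Ch^β. By Plancherel's theorem and self-similarity, a:=∫ψf₀≽h^{2β}, with a logarithmic exponent independent of K₁. If σ≥Lh, then
$$\Big|\int\psi f_{P,\sigma}\Big|\le\int_{|\xi|\ge1/(2h)}e^{-\sigma^2|\xi|^2/2}d\xi\le a/4.$$

Consider the test ϕₙ=1{n^{−1}∑ψ(Xᵢ)<a/2}. By Hoeffding's inequality, its errors under f₀ and under all such f_{P,σ} are at most exp(−cna²/h^{2β}). This is o(e^{−Ξ_s}) for K₁ large.

By (29), σ<Lh a posteriori. Hence σ≈s, and part (a) completes the proof. ∎

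## 6. Proof of Theorem 3

**(a)** Use the rescaling of Section 4, and build F^B from the variables Eᵢ in (17). Put aₙ=nσ^{β+1}+√(nσ)≥1.

By Theorem 2(a), (15) and (16), with probability 1−o(1) we have G∈𝒢 and
$$\sup_y|\lambda_G(y)-n\sigma f_0(\sigma y)|\preceq a_n.$$
Together with (12), this gives, for all intervals U of length at most 4L,
$$N(U)\preceq n\sigma,\qquad\Big|N(U)-\int_U\lambda_G\Big|\preceq a_n. \tag{33}$$

Fix t∈ℝ and let V=[t−2L,t+2L]. Let h(θ)=Φ(t−θ), where Φ is the standard normal distribution function, so that G(h)=∫_{−∞}^tλ_G. Define
$$b(y)=\frac{\int h(\theta)\varphi(y-\theta)G(d\theta)}{\lambda_G(y)},\qquad w=b-1_{(-\infty,t]}.$$
We need three facts.

1. We have **E**[h(θᵢ)|G]=b(Yᵢ), and ∫wλ_G=0 by Fubini's theorem.
2. The function b takes values in [0,1] and is nonincreasing. Indeed, b′(y) is the covariance of θ and the decreasing function h(θ) under the law proportional to φ(y−θ)G(dθ).
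3. Splitting according to whether |θ−y|≥|y−t|/2 gives
$$\int\varphi(y-\theta)\,|h(\theta)-1\{y\le t\}|\,G(d\theta)\le|G|e^{-|y-t|^2/8}. \tag{34}$$

Write ξᵢ=h(θᵢ)−1{Yᵢ≤t}. By (17) and the first fact,
$$\begin{aligned}G(h)-\sum_iE_i1\{Y_i\le t\}={}&G_0(h)+\sum_{Y_i\notin V}E_i\xi_i-\int_{V^c}w\lambda_G\\&+\sum_{Y_i\in V}(E_i-1)\xi_i+\sum_{Y_i\in V}\big(h(\theta_i)-b(Y_i)\big)\\&+\int_Vw\,(dN-\lambda_G\,dy).\end{aligned}$$
We bound the three lines on the event where (16), (18) and (33) hold. Each bound fails with additional probability O(η).

*First line.* By (34) and G∈𝒢, the conditional expectation of ∑_{Yᵢ∉V}|ξᵢ| given G is at most n·exp(4L−L²/2). So this sum is at most 1, except with probability η. Also ∫_{V^c}|w|λ_G≤1 by (34). With (18), the line is at most 2L+1 in absolute value.

*Second line.* Apply Bernstein's inequality to the first sum, conditionally on (θᵢ). Apply Hoeffding's inequality to the second, conditionally on G. Both are at most C(√(L·N(V))+L)≼aₙ in absolute value.

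*Third line.* The function w is a difference of two monotone functions with values in [0,1]. Their superlevel sets in V are intervals. So (33) shows that the integral is ≼aₙ in absolute value.

A union bound gives the estimate at t=Y₁,…,Yₙ simultaneously. Both t↦∫_{−∞}^tλ_G and t↦∑Eᵢ1{Yᵢ≤t} are nondecreasing. The second has jumps at most L, and their total masses differ by |G₀|≤L. The estimate therefore extends to all t. Normalizing with (16) gives ‖F−F^B‖_∞≼aₙ/n, which is (a).

**(b)** Under the stated condition on σ, part (a) gives √n‖F−F^B‖_∞→0 a posteriori.

Lo's theorem [L87] states that, conditionally on almost every data sequence, √n(F^B−𝔽ₙ) converges weakly to the F₀-Brownian bridge. This proves the first assertion.

For bounded ψ, the Lindeberg central limit theorem gives (2) with F^B in place of F. It remains to show that ∫ψ d(F−F^B)=o(n^{−1/2}) in probability. For ψ of bounded variation this follows from the uniform bound.

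Now let ψ be bounded and Hölder of exponent s∈(1/2,1], and suppose σ≈h:=n^{−1/(2β+1)}. Put ψ̃=ψ∗φ_h. Then ‖ψ−ψ̃‖_∞≤Ch^s and ‖ψ̃′‖_∞≤Ch^{s−1}.

By (19) and the tail assumption, the region {|x|>2R} contributes ≼1/n to the integrals below. On [−2R,2R], integration by parts with (a), and Theorem 2(a), give
$$\Big|\int\tilde\psi\,d(F-F^B)\Big|+\Big|\int(\psi-\tilde\psi)\,d(F-F_0)\Big|\preceq h^{s+\beta}=n^{-1/2}h^{s-1/2}.$$
The remaining term ∫(ψ−ψ̃)d(F₀−F^B) has mean square at most Ch^{2s}/n. This proves (2).

**(c)** Use (31) with hᵢ=nᵢ^{−γ}/L, where L is evaluated at nᵢ and (nᵢ) grows sufficiently fast. Integration by parts gives
$$\Big|\int\psi_h(f_0-f_{P,\sigma})\Big|\le Ch^{-1}\|F-F_0\|_\infty .$$
So (32) yields ‖F−F₀‖_∞≽n^{−γ(β+1)} along (nᵢ), for all P and all σ≥n^{−γ}. Since γ(β+1)<1/2, the claim follows. ∎
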